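\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Lat}{\mathscr{L}}
\newcommand{\Tor}{\mathcal{T}}
\newcommand{\Well}{\mathscr{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem{teo}{Theorem}
\newtheorem{lem}[teo]{Lemma}

\begin{document}

\title{Typical Instability of Analytic Elliptic Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every number $n\ge4$ of degrees of freedom, almost every
real analytic Hamiltonian with an elliptic equilibrium of indefinite
quadratic part has orbits homoclinic to the equilibrium in each of its
neighborhoods. In particular the equilibrium is Lyapunov unstable. This
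proves the measure-theoretic form of a conjecture of Arnold in these
dimensions. No convexity of the Birkhoff normal form is assumed.

\vspace*{1ex}
\noindent
Math.\ Class.: 37J25, 37J40, 70H08, 70H14, 11J83
\end{abstract}

\section{Introduction}

Let the origin be an elliptic equilibrium of a real analytic Hamiltonian
system with $n$ degrees of freedom. In complex symplectic coordinates
$z_l=\sqrt{I_l}\,\ee^{\imag\theta_l}$ the Hamiltonian reads
\begin{equation}\label{eq:H}
  H_0=\omega\cdot I+O(z^3),\qquad \omega\in\R^n .
\end{equation}
When all frequencies $\omega_l$ have one sign, conservation of energy makes
the origin stable. Otherwise the nonlinear terms decide. For non-resonant
$\omega$ they have a Birkhoff normal form
$\omega\cdot I+\frac12A(I,I)+\dots$. The Kolmogorov condition asks that the
quadratic form $A$ be non-degenerate. The isoenergetic, or twist, condition
asks the same of its restriction to $\omega^\perp$. Under either one, KAM
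tori fill most of a small neighborhood. For $n=2$ the twist condition
implies stability, because the tori separate the energy levels.

Dullin and V\~u Ng\d{o}c \cite{DV} examined the two conditions near a
loxodromic focus-focus equilibrium of an integrable system. They found that
the first holds and that the second fails along a curve. Their motivation
was the dynamics which a generic perturbation creates among the KAM tori
near an equilibrium. We take up this question for elliptic equilibria, where
even stability is at stake. Arnold conjectured \cite[Section 1.8]{Arnold94}
that for $n\ge3$ and frequencies of both signs the equilibrium of a generic
analytic Hamiltonian is unstable, see also \cite{FK}.

In the smooth category Douady \cite{Douady} proved that instability is dense.
Kaloshin, Mather and Valdinoci \cite{KMV} treated convex resonant fixed
points of maps in dimension four, and Fayad, Marco and Sauzin \cite{FMS}
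constructed a Gevrey example that attracts an orbit. The first non-resonant
analytic examples of instability are due to Fayad \cite{Fayad}. The closest
earlier result is that of Fayad, Paradela, Saprykina and Seara \cite{FPSS}:
for $n\ge5$ a non-degenerate \emph{integrable} Hamiltonian with an indefinite
elliptic equilibrium can be approximated by unstable analytic ones. Generic
Arnold diffusion is the subject of \cite{BKZ} in the smooth convex case, and
of the recent preprint \cite{AD} in the analytic case. Near an equilibrium
one has to diffuse through infinitely many scales with a single Hamiltonian,
and we do not use these results.

To say what ``almost every'' means, fix $\varrho>0$ and put
\begin{equation}
  H=H_c=H_0+\sum_{|a|+|b|\ge3}\varrho^{|a|+|b|}c_{ab}\,z^a\bar z^b,
  \qquad c_{ba}=\bar c_{ab}.
\end{equation}
The free real and imaginary parts of the $c_{ab}$ are independent and
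uniformly distributed in $[-1,1]$. We will prove the following

\begin{teo}\label{teo:main}
Let $n\ge4$. Almost every $\omega\in\R^n$ with components of both signs has
the following property. For every real analytic germ $H_0$ of the form
\eqref{eq:H}, every $\varrho>0$ and almost every $c$, each neighborhood of
the origin contains a non-constant orbit of $H_c$ that tends to the origin
as $t\to\pm\infty$. In particular the origin is Lyapunov unstable.
\end{teo}

Since $H_0$ is arbitrary, instability is prevalent. Taking $\varrho$ small
shows that it is also dense, for uniform convergence on a fixed complex
polydisc, among \emph{all} Hamiltonians \eqref{eq:H} with frequencies of both
signs. The theorem does not cover $n=3$, and it does not assert genericity
in the sense of Baire.

The orbit follows a transition chain of whiskered tori \cite{Arnold64} along
resonances. Usually such a chain must cross stronger resonances. We avoid
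them by keeping one action, $I_n$, exponentially small. Its logarithm changes
the relative strength of the resonances, while their position is unaffected.
At every scale some value of $I_n$ makes a single resonance dominate all
others along a whole segment (Section~\ref{sec:res}). At the end of the
segment we vary $I_n$ until the next resonance captures the orbit
(Sections~\ref{sec:nf} and \ref{sec:cap}). The random coefficients give lower
bounds for the twist and for the splitting of the whiskers
(Sections~\ref{sec:twist}--\ref{sec:gap}). The orbit is constructed in
Section~\ref{sec:chain}.

Several ideas are borrowed. An action serves as a coupling parameter in
\cite{Fayad,FPSS}, where it is conserved. The gain obtained by varying the
shape of a box is that of multiplicative Diophantine approximation
\cite{Gallagher}. Capture into resonance is described in \cite{Neishtadt}.
Crossing gaps on secondary tori comes from \cite{DLS}, analytic approximation
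of localized perturbations from \cite{BT,GT}, and variational shadowing from
\cite{Bessi}.

Throughout, $C$ denotes various constants. In an exponent it depends only on
$n$. All estimates are meant close enough to the origin.

\section{Resonances}\label{sec:res}

Number the coordinates so that $\omega_1,\dots,\omega_{n-1}$ have both signs.
Let $r=2^{-j}$ and $\upsilon>0$. A \emph{shape} is a pair $(N,S)$ with
$rN^{n-1}S=\upsilon$. It is determined by the ratio $N/S$, and the map
\[
 X(q)=\Big(\frac{q\cdot\omega}{rN\omega_1},\frac{q_2}N,\dots,
      \frac{q_{n-1}}N,\frac{q_n}S\Big)
\]
sends $\Z^n$ to a lattice of covolume $1/\upsilon$.

\begin{lem}\label{lem:arith}
For almost every $\omega$ the following holds. Let $U_0,U_1$ be open balls in
$\{x_n>0\}$, let $C_0>0$ and $0<\eta<1/(10n)$. Then there is $\upsilon>0$
such that for every large $j$ there are a shape $(N_j,S_j)$ and
$k_j\in\Z^n$ with
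\begin{enumerate}
\item[(i)] $X(k_j)\in U_{j\bmod 2}$;
\item[(ii)] $|X(q)|>C_0$ for all $q\in\Z^n\setminus\Z k_j$;
\item[(iii)] $N_j/S_j$ is in $[r^{-\eta},r^{-2\eta}]$ for odd $j$, and in
  $[r^{-3\eta},r^{-4\eta}]$ for even $j$;
\item[(iv)] $k_j,k_{j+1}$ are part of a basis of $\Z^n$.
\end{enumerate}
\end{lem}

\proof
Countably many data suffice, so we fix them, with $U_i\subset\{|x|<C_0\}$.
We may take $\omega_1=1$ and $(\omega_2,\dots,\omega_n)$ uniformly
distributed modulo $1$. Let $\Lambda$ be a power of $2$ of order $j^C$, with
$C$ large. We use the shapes in (iii) whose ratio is a power of $\Lambda$, in
decreasing order of the ratio. Their number is of order $j/\log j$. Passing
to the next shape maps $x=(x',x_n)$ to $(\Lambda^{1/n}x',x_n/Q)$, where
$Q=\Lambda^{(n-1)/n}$.

Call a lattice round if it has no non-zero vector shorter than $j^{-2}$. It
then has a basis of vectors shorter than $j^{2n}$. Summing over $q$ shows
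that all lattices used for $j-1$, $j$, $j+1$ are round, except with
probability $O(j^{1-2n})$.

For $g\in\R\times\Z^{n-2}$ substitute
\[
 \omega_n\to\omega_n+rg_1-\sum_{l=2}^{n-1}g_l\omega_l,\qquad
 q_l\to q_l+g_lq_n\quad(2\le l\le n-1).
\]
This preserves the law of $\omega$ and shears the lattice by
$x'\to x'+x_nt$, with $t=gS/N$. We may therefore fix $\omega$ and choose $g$
at random. For each shape divide the space of $g$ into cubes of side
$\epsilon N/S$, where $\epsilon$ is a small power of $2$ depending on the
$U_i$. These partitions are nested. We take $g$ uniformly in the cube of the
first shape that contains $0$.

\emph{Claim.} Let $k,k'$ be primitive vectors of length at most $1/r$.
Suppose the lattice $\Gamma$ of a shape is round for some $g$ in a cube of
that shape. Then for a fixed positive proportion of the subcubes there is a
vector that satisfies (i) and (ii) for the next shape on the whole subcube,
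and that is part of a basis with $k$ and also with $k'$.

Call $x\in\Gamma$ a candidate if $x_n/Q$ is close to the last coordinate of
the centre of $U_{j\bmod2}$ and $t=-x'/x_n$ lies in the middle half of the
cube. There are at least $\upsilon Q^n/C$ candidates, and each satisfies (i)
on some subcube.

Up to a fraction $o(1)$ the candidates are a union of cubes of side $j^4$
with respect to the short basis $(e_i)$ of $\Gamma$. Now $k,x$ are part of a
basis unless a prime $p$ divides the image of $x$ in $\Z^n/\Z k$. In each
such cube this happens for a fraction $(1+o(1))p^{1-n}$ if $p\le j^2$, and
$O(j^{-2})$ if $p>j^2$. Let $e_1$ have non-zero image. Only $O(j)$ primes
divide that image. On all but a fraction $o(1)$ of the lines parallel to
$e_1$, the image of $x\wedge e_1$ is a non-zero constant of size at most
$r^{-C}$. Only its $O(j)$ prime divisors matter on that line, and a large one
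that does not divide the image of $e_1$ affects a fraction $O(j^{-2})$ of the
line. So the large primes remove a fraction $o(1)$. As
$2\sum_pp^{-3}<1/2$, half of the candidates are admissible for both $k$ and
$k'$.

If an admissible candidate violates (ii) on its subcube, it lies in a
primitive plane sublattice of covolume $\Delta\le CQ^{(n-2)/(n-1)}$. Such a
plane contains $O(1+Q^2/\Delta)$ primitive vectors of length $O(Q)$. To count
the planes of covolume at most $\Delta$, choose a shortest vector $y$, of
length $O(\sqrt\Delta)$, and then a point of length at most $\Delta/|y|$ in
the projection of $\Gamma$ along $y$. This gives
$O(\upsilon^2\Delta^n+j^C(1+\Delta^{n-1}))$ planes. Summing over dyadic
$\Delta$, we lose $O(\upsilon^2Q^n)+o(Q^n)$ candidates, which is a small
fraction if $\upsilon$ is small. By (ii) the remaining ones have different
subcubes. Since there are $\Lambda^{n-1}=Q^n$ subcubes, the claim follows.

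Hence the probability that all lattices are round and all shapes fail is at
most $\exp(-j/(C\log j))$. This settles the even $j$. For odd $j$ the shears
move the lattices of $j\pm1$ by $o(1)$. When these are round, $k_{j\pm1}$
therefore come from a list of $j^C$ vectors that is independent of $g$. We
apply the claim to all pairs $k,k'$ of primitive vectors from the list. The
Borel--Cantelli lemma concludes. \qed

\vspace{1ex}

We now choose the balls. Fix $\nu\in\omega^\perp$ with
$\nu_1,\dots,\nu_{n-1}>0$ and $\nu_n=0$. Fix a three-dimensional space
$\Pi\subset\{I_n=0\}$ that contains $\nu$ and is not contained in
$\omega^\perp$. The coefficients of $I_lI_m$ in $H_c$ translate $A$. So almost
surely $A$ is non-degenerate on $\R^n$, on $\omega^\perp$, on
$\Pi\cap\omega^\perp$ and on $\R\nu$. It suffices to prove the theorem for
$A$ in a small neighborhood of one such form $A_0$.

Replacing $H$ by $-H$ if necessary, we find $\kappa\in\Pi\cap\omega^\perp$
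with $A_0(\kappa,\nu)=0$ and $A_0(\kappa,\kappa)=1$. For a small
$\epsilon>0$ let $\kappa_j$ be $\kappa+(-1)^j\epsilon\nu$, normalized by
$A_0(\kappa_j,\kappa_j)=1$. Then $A_0(\kappa_0,\kappa_1)$ is close to $1$ and
different from $1$. The points
\[
 I^{(j)}=2^{-j}\big(\nu-(-1)^j\tfrac13\epsilon A_0(\nu,\nu)\kappa\big)
\]
satisfy $A_0(\kappa_j,I^{(j)}-I^{(j+1)})=0$. We choose small balls $U_i$ so
that (i) means
\[
 k_j\approx N_j\kappa_j,\qquad
 k_j\cdot\omega\approx-N_jA_0(\kappa_j,I^{(j)}),\qquad
 (k_j)_n\approx S_j .
\]
Thus the resonance $k_j\cdot(\omega+AI)=0$ runs close to the segment from
$I^{(j+1)}$ to $I^{(j)}$. The $k_j$ do not depend on $c$.

\section{Normal Form}\label{sec:nf}

Two standard tools will be used repeatedly.

\begin{lem}\label{lem:av}
Let a torus act in a Hamiltonian way on complex domains $D_t$, $1\le t\le2$,
with $\mathrm{dist}(D_t,\partial D_{t'})\ge(t'-t)/L$ and $L$ large. Let $h$
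be a function of the momenta of the action, so that $\{h,\cdot\}$ multiplies
each harmonic by a divisor. Let $\pi$ be the projection on a symmetric set of
at most $L$ harmonics whose divisors exceed $1/L$ in modulus. If
$|f|\le L^{-2C}$ on $D_2$, there is an exact symplectic $\Phi:D_1\to D_2$ with
$(h+f)\circ\Phi=h+f'$ and
\[
 |\Phi-\mathrm{id}|\le L^C|f|,\qquad |f'-f+\pi f|\le L^C|f|^2,\qquad
 |\pi f'|\le\ee^{-L}.
\]
It depends holomorphically on $h$ and $f$, and is real if they are.
\end{lem}

\proof
Solve $\{h,\chi\}=-\pi f$ and apply the time-one map of $\chi$. By Cauchy's
estimate the new perturbation is $f-\pi f+O(L^{C'}|f|\,|\pi f|)$ on a domain
with $t$ smaller by $1/L$. Repeat this $L$ times. \qed

\begin{lem}\label{lem:meas}
Let $F$ be a real holomorphic map with $p$ components, bounded by
$\Lambda\ge2$ on the complex $1/\Lambda$-neighborhood of $B\subset[-1,1]^m$.
If $\dee F$ has a right inverse of norm at most $\Lambda$ at each point of
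$B$, then $\{c\in B:|F(c)|\le\beta\}$ has measure at most
$\Lambda^{C(m)}\beta^p$.
\end{lem}

\proof
Cover $B$ by $\Lambda^{C(m)}$ balls on which $F$ is part of a coordinate
system. \qed

\vspace{1ex}

We may assume that $\omega$ is Diophantine with exponent $n$. We use the
Birkhoff normal form with estimates \cite{DG}, \cite[Proposition 2.5]{BFN} in
the following form. For each $d$ there is a real symplectic map
$\Phi_d=\mathrm{id}+O(z^2)$, from the complex ball of radius $d^{-C}/C$ into
a fixed ball on which $H$ is bounded, such that
$H\circ\Phi_d=h_d(I)+O(z^{d+1})$. It is built degree by degree. So it depends
holomorphically on the $d$-jet of $H$ alone, and
$\Phi_{d+1}-\Phi_d=O(z^d)$.

Fix a small $\alpha>0$ depending on $n$, and then a much smaller $\eta$. From
now on $r=|I|$ is the size of the actions at the point considered, which is
comparable to $2^{-j}$. Put
\[
 R=r^\alpha,\qquad d=\lfloor r^{-7\eta}\rfloor,\qquad L=\exp(r^{-6\eta}).
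\]
By Schwarz's lemma the Birkhoff remainder and $\Phi_{d+1}-\Phi_d$ are smaller
than $\ee^{-d}$ for $|z|\le3R$. The derivative of $h_d$ with respect to the
coefficient of $I^a$, $2\le|a|\le4$, is a fixed multiple of
$I^a+O(I^{|a|+1})$. The monomials $I_1^2I^a$, $|a|\le2$, realize all 2-jets
at a point where $I_1$ is of order $r$. Hence at such a point
\begin{equation}\label{eq:jet}
 \text{the derivative of the 2-jet of $h_d$ in $c$ has a right inverse of
 norm $\le r^{-C}$.}
\end{equation}

Our path in action space consists of legs and vertices. The $j$-th
\emph{leg} lies in the translate of $\Pi$ with $I_n=2^{-jN_j/S_j}$, and is
defined by $h_d=0$ and $k_j\cdot\nabla h_d=0$. Its ends, near $I^{(j)}$ and
$I^{(j+1)}$, are the points where $k_{j-1}$ and $k_{j+1}$ become resonant. At
a \emph{vertex} we impose $h_d=0$ and both resonances, and let $I_n$ run
between its values on the two legs. Let $\Lat$ be the lattice generated by the
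resonant vectors. It has rank one on a leg and rank two at a vertex, and it
is primitive. Note that $I_n$ is smaller than every power of $r$ and much
larger than $1/L$.

\begin{lem}\label{lem:vertex}
Almost surely, at all but finitely many vertices
$|q\cdot\nabla h_d|\ge r^C$ for all $q\in\Z^n\setminus\Lat$ with
$|q|\le1/r$.
\end{lem}

\proof
Fix a point of $\Pi$ near $I^{(j)}$ and three independent integer vectors
$q_i$ of length at most $1/r$. By \eqref{eq:jet} and Lemma~\ref{lem:meas},
$h_d$ and the $q_i\cdot\nabla h_d$ are all $O(\beta)$ with probability at most
$r^{-C}\beta^4$. Sum over the $q_i$ and over a net of $r^{-C}\beta^{-3}$
points, and take for $\beta$ a high power of $r$. \qed

\vspace{1ex}

Take centres $I^0$ from a net of mesh $L^{-2}$ in these translates of $\Pi$.
For a centre near the path define
\[
 \|q\|=\sum_l|q_l|\log\big(R/\sqrt{I^0_l}\big),\qquad
 W=\min_k\|k\|,\qquad E=\ee^W,
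\]
where $k$ runs over the generators of $\Lat$. A generator is \emph{leading}
if $\|k\|\le\frac32W$. We call a quantity \emph{moderate} if it is at most
$E^C$, and \emph{mild} if it is at most $E^{o(1)}$. Since $W\ge r^{-1/(2n)}$,
all quantities $\exp(r^{-C\eta})$ are mild.

Every non-zero vector of $\Lat$, other than the leading generators and their
negatives, has $\|q\|\ge\frac32W$. To see this at a vertex, let $k$ be the
generator of odd index and $k'$ that of even index. Write $\|k\|=B+T$ and
$\|k'\|=B'+T'$, where $T,T'$ are the terms with $l=n$. By (iii) we have
$B=o(B')$ and $T'=o(T)$. Along the vertex $B=O(T)$ and $T'=O(B')$. If
$\|mk+m'k'\|\le2W$, it follows that $|m'|\le C+o(|m|)$ and
$|m|\le C+o(|m'|)$, so $m,m'$ are bounded. For $mm'\ne0$ the weight is then
at least $(1-o(1))(B'+T)\ge(2-o(1))W$.

Let $C_1$ be a large constant depending on $n$, to be fixed in
Section~\ref{sec:twist}. The vectors $q\notin\Lat$ with $\|q\|\le C_1W$
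satisfy $|q\cdot\nabla h_d|\ge r^C$ near $I^0$. At a vertex this is
Lemma~\ref{lem:vertex}. On a leg it follows from (ii) for large $C_0$,
because all coordinates of $X(q)$ but the first are bounded. Remove these
harmonics from the Birkhoff remainder by Lemma~\ref{lem:av}, on the domain
$|I-I^0|<1/L$, $|\Im\theta_l|<\log(R/\sqrt{I^0_l})$. For
$|\Im\theta|\le1$ we obtain
\begin{equation}\label{eq:nf}
 H=h(I)+\sum_{q\in\Lat\setminus0}a_q(I)\,\ee^{-\|q\|}\ee^{\imag q\cdot\theta}
   +O(E^{1-C_1}),\qquad |a_q|\le1,
\end{equation}
with $h=h_d+O(\ee^{-d})$. In each of these charts we correct the path
slightly by using $h$ instead of $h_d$.

\begin{lem}\label{lem:chart}
(a) Consider the map that sends $c$ to the 2-jet of $h$ and the leading $a_k$
at a given point. Restricted to boundedly many coefficients, its derivative
has a right inverse of norm at most $E^{C\alpha}$.

(b) Almost surely, for large $j$, the leading coefficients satisfy
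$|a_k|\ge E^{-C\alpha}$ all along the path.

(c) Two charts with neighboring centres differ by a map
$(\theta,I)\mapsto(\theta+\Theta(I),I)+O(E^{-1+o(1)})$. Their functions $h$
differ by $O(E^{-1+o(1)})$. On the path their leading harmonics differ, apart
from the shift $\Theta$, by $O(E^{-2+o(1)})$.
\end{lem}

\proof
(a) Use the coefficients from \eqref{eq:jet}. For each leading $k$ use also
the monomial $\prod I_l^{|k_l|/2}\ee^{\imag k\cdot\theta}$, divided by
$R^{|k|}$, where $|k|=\sum|k_l|$. This normalization costs a factor
$(\varrho R)^{-|k|}\le E^{C\alpha}$. Since $|k|>d$, the monomial does not
affect $\Phi_d$. Its composition with $\Phi_d$ is bounded by
$(1+o(1))^{|k|}$, so all entries of the Jacobian matrix are mild.

Replacing $R$ by $R'=r^{1/3}$, while removing the same harmonics, conjugates
the matrix by a diagonal one. Now $|k|R'\to0$, so composition with $\Phi_d$
changes the normalized monomials by $o(1)$. By Lemma~\ref{lem:av} and Cauchy's
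estimate, the derivative of the $a_k$ in these directions is
$\mathrm{Id}+o(1)$, and that of the jet is $O(L^C)$. The derivative of the
$a_k$ in the directions of \eqref{eq:jet} is $O(L^C\ee^{-d})$. Hence the
determinant is at least $r^C$ in modulus.

(b) The path lies in an affine space of dimension $m=2+\mathrm{rank}\,\Lat$.
At a point of the path with $|a_k|\le\beta$, the $m+1$ real functions $h$,
$\Re a_k$, $\Im a_k$ and the resonant frequencies are all $O(\beta)$. Their
Lipschitz constants are mild. By (a), Lemma~\ref{lem:meas} and a net argument
this has probability at most $\beta E^{C\alpha}$ in each chart. The number of
charts for each $j$ is at most $L^C$, so we can take $\beta=E^{-C'\alpha}$.

(c) The transition $(\theta,I)\mapsto(\theta+\Theta,I+U)$ is exact symplectic
and $L^C\ee^{-d}$-close to the identity. In both charts
$\dot I=O(E^{-1+o(1)})$, so $\nabla h\cdot\partial_\theta U$ has this size.
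By the Kolmogorov condition $q\cdot\nabla h$ has gradient of order $|q|$. By
the maximum principle, dividing the $q$-th harmonic by it costs a mild
factor. Thus $\partial_\theta U=O(E^{-1+o(1)})$. Exactness gives the same
bound for $U$, and symplecticity gives it for $\partial_\theta\Theta$. It
follows that $U\cdot\dee\theta$ is closed up to $O(E^{-2+o(1)})$, so the
harmonic $U_k$ is parallel to $k$ up to this error. Now compare the harmonics
of $H$, using $k\cdot\nabla h=0$. \qed

\section{Capture}\label{sec:cap}

Let $I_*$ be a point of a vertex and $A_*=h''(I_*)$. Write $k=N\hat k$ and
$k'=MN\hat k'$, with $\hat k,\hat k'$ of unit length for $A_*$. By (iii),
$M$ lies between $r^{-\eta/(2n)}$ and $r^{-\eta}$. Put
$b=A_*(\hat k,\hat k')$ and $D=1-b^2$. Then $|D|<1/10$, and $D$ is bounded
away from zero. It may have either sign.

Let $\eps_1,\eps_2$ be the amplitudes $2|a_q|\ee^{-\|q\|}$ of $k$ and $k'$ at
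$I_*$, replaced by zero for a generator that is not leading. For a small
constant $\mu_*$ put $\eps=\max(\eps_1,\eps_2/\mu_*)$ and
$\mu_i=\eps_i/\eps$. By Lemma~\ref{lem:chart}, $\eps=E^{-1+O(\alpha)}$. We
introduce the variables
\[
 I=I_*+\sqrt\eps\,(p_u\hat k+p_v\hat k'+J),\qquad
 u=k\cdot\theta+\text{const},\qquad Mv=k'\cdot\theta+\text{const},
\]
where $J$ is $A_*$-orthogonal to $\Lat$. Together with the angles conjugate
to $J$, which we call fast, they are symplectic up to the factor
$\sqrt\eps/N$. The Hamiltonian $K=H/\eps$ becomes
\begin{gather}
 K=K_0+\Omega\cdot J+\tfrac12A_*(J,J)+\text{const}+f+O(E^{3-C_1}),
   \label{eq:K}\\
 K_0=\tfrac12(p_u^2+2bp_up_v+p_v^2)+\mu_1(\cos u-1)+\mu_2(\cos Mv-1).
   \nonumber
\end{gather}
Here $\Omega=\nabla h(I_*)/\sqrt\eps$. The term $f$ does not depend on the
fast angles, and $f=O(E^{-1/3})$ on a fixed complex domain. It collects the
cubic terms of $h$, the variation of the $a_k$, and the other harmonics of
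$\Lat$. On a leg we do the same without $(v,p_v)$, and $K_0$ is a pendulum.
By Lemma~\ref{lem:chart}(c), the variables belonging to neighboring charts
agree up to a translation of the angles and an error $O(E^{-1/3})$.

At each end of a vertex only the generator of the adjacent leg is leading, by
(ii). So along a vertex $(\mu_1,\mu_2)$ moves from $(1,0)$ to $(0,\mu_*)$ on
the two segments $\mu_1=1$ and $\mu_2=\mu_*$. The motion is continuous up to
errors that can be included in $f$.

\begin{lem}\label{lem:model}
Let $\mu_*$ be small and $M$ large, and consider $K_0$ near the energy
$1/(2D)$.

(a) For $\mu_1=1$ there is a hyperbolic periodic orbit $\gamma$ near $u=0$.
For $\mu_2=\mu_*$ there is one, $\gamma'$, near $v=0$. The multipliers are
positive, and the derivative of the period with respect to the energy is at
least $M^{-C}$ in modulus.

(b) For each of the two orbits, one branch of the stable and one of the
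unstable manifold cut the section $u=-\pi$, respectively $Mv=\pi$, in graphs
over the other angle.

(c) For $(\mu_1,\mu_2)=(1,\mu_*)$ there are transversal heteroclinic orbits
from $\gamma$ to $\gamma'$ and back.

The times involved are at most $M^C$. The derivatives and inverse angles are
at most $\exp(M^C)$, which is mild.
\end{lem}

\proof
The kinetic energy equals $\frac12\dot u^2+\frac12Dp_v^2$, and also
$\frac12\dot v^2+\frac12Dp_u^2$. For $(\mu_1,\mu_2)=(1,0)$ the variable $u$
moves as a pendulum. On $Dp_v=-1$ we have $\dot v=b\dot u-1$, and $\gamma$ is
given by $u=0$. Where $\dot v$ is bounded away from zero, take $v$ as time
and $(u,p_u)$ as variables. The term $\mu_2\cos Mv$ then changes the vector
field and its derivatives in $(u,p_u)$ and in the energy by $O(\mu_2)$,
uniformly in $M$. This region contains $\gamma$ and the separatrix with
$\dot u<0$. That proves (a) and (b) for $\gamma$.

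For $\mu_2=\mu_*$ use the time $M\sqrt{\mu_*}\,t$. Up to terms $O(1/M)$, which
are smooth in $1/M$, the angle $Mv$ moves as a pendulum and $(u,p_u)$ is at
rest. The normally hyperbolic manifold $v=\dot v=0$ and its whiskers persist
and depend smoothly on $1/M$ \cite{Fenichel}. The limiting slow motion is
$\dot u^2=1+2D\mu_1(1-\cos u)$, which is a rotation. Taking $\dot u>0$ gives
$\gamma'$ and proves (a) and (b) for it.

For (c) put $\En=\frac12\dot v^2+\mu_*(\cos Mv-1)$. While $\En>0$ and
$\dot v<0$ we have $\dot v^2\ge2\En$ and
\[
 \frac{\dee\En}{\dee v}=b\sin u,\qquad
 \frac{\dee u}{\dee v}=b+\frac{Dp_u}{\dot v},
\]
where $p_u$ is a smooth function of $(u,\En)$. On the section $Mv\equiv\pi$
the stable manifold of $\gamma'$ is a graph $\En=m(u)/M$, with $m$ close to
$\pi b\sin u$ and $m'$ bounded.

On the separatrix with $\dot u>0$ of the system $\mu_2=0$, the function $\En$
decreases to zero near $u=\pi/3$. Fix a small $c_1$ and let $\mu_*\ll c_1$.
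At a fixed $v=v_1$ the unstable manifold of $\gamma$ contains a curve
parametrized by $\En=\tau\in[c_1,2c_1]$, with
$\partial_\tau u=O(c_1^{-1/2})$. Follow it as $v$ decreases. Then $u$ stays
near $\pi/3$ and $\dee\En/\dee v\ge1/2$. The variational equations are
\[
 \frac{\dee}{\dee v}\partial_\tau\En=O(1)\,\partial_\tau u,\qquad
 \frac{\dee}{\dee v}\partial_\tau u
   =O(\En^{-1/2})\,\partial_\tau u+O(\En^{-3/2})\,\partial_\tau\En .
\]
They give $\partial_\tau u=O(\En^{-1/2})$ and
$\partial_\tau\En=1+O(\sqrt{c_1})$. Choose a section $Mv\equiv\pi$ which the
orbit $\tau=3c_1/2$ reaches with $10/M\le\En\le C/M$. On it $\En-m(u)/M$ has
$\tau$-derivative close to $1$ as long as $\En\ge1/M$. Decreasing $\tau$
therefore produces a simple zero, which is the heteroclinic orbit. The
symmetry $(u,v,t)\to(-u,-v,-t)$ gives the opposite one. The bounds follow from
Gronwall's inequality. \qed

\section{Twist Condition}\label{sec:twist}

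Near the family of orbits $\gamma$ or $\gamma'$ there are symplectic Floquet
coordinates, with mild bounds, in which
$K_0=g(J_0)+\lambda(J_0)xy+O_3(x,y)$. Here $J_0$ is the action of the
periodic orbit, and $1/|g''|$ is mild by Lemma~\ref{lem:model}. On a leg we
use the saddle of the pendulum, and $J_0$ is absent.

Rescale $x,y$ by a mild factor and the actions by its square. This makes the
cubic terms small enough for Lemma~\ref{lem:av} with the parameter
$\exp(r^{-C\eta})$. We apply it to the cubic terms and to $f$. The torus
rotates the angle of the periodic orbit, and it acts by
$(x,y)\to(\ee^{\imag t}x,\ee^{-\imag t}y)$. The divisors
$\imag lg'+m\lambda$ have mild inverses. On a domain of mild inverse size we
get
\begin{equation}\label{eq:win}
 K=\hh(P,xy)+O(\delta),\qquad P=(J_0,J)\in\R^{n-1},\qquad\delta=E^{4-C_1},
\end{equation}
where $\hh(P,0)=g(J_0)+\Omega\cdot J+\frac12A_*(J,J)+\text{const}
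+O(E^{-1/4})$. Let $\vartheta$ be the angles conjugate to $P$, and
$\varpi=\partial_P\hh(P,0)$ their frequencies. Their harmonics $q$ form a
lattice of mild distortion, which we regard as lying in the space of $P$. Up
to an affine map, $P$ is the vector of periods of $I\cdot\dee\theta$. This
identifies the variables $P$ of neighboring points $I_*$.

The form $A_*$ is non-degenerate on $\Omega^\perp$ and on the span of $\Lat$.
Hence the Hessian $\hh''$ in $P$, restricted to the tangent spaces of
$Z=\{\hh(P,0)=0\}$, has a mild inverse. This is the twist condition.
Equivalently, $(t,P)\mapsto t\varpi(P)$ is a local diffeomorphism on
$\R_+\times Z$, with moderate bounds near $t=1$. As coordinates $w\in\R^{n-2}$
on $Z$ we use $J_0$ and the part of $J$ orthogonal to $\Omega$.

A \emph{window} is a ball in $w$ of mild inverse radius, centred where this
part of $J$ is zero and, at a vertex, $g=1/(2D)$. We take windows at points
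$I_*$ spaced by $E^{-3}$ along the path. At the end of a leg the normal forms
of rank one and two both apply. There we add a mild number of windows of rank
one, with bounded centres $J$, which lead to the first window of the vertex.
Consecutive windows then overlap in a fraction $E^{-o(1)}$ of their volume.
The exception is $(\mu_1,\mu_2)=(1,\mu_*)$, where we pair the windows of
$\gamma$ and $\gamma'$. Matching the points of $Z$ with the same $J$ is a map
of mild distortion between them, and it gives an overlap of the same kind.

A \emph{cell} of size $\epsilon$ is a box in the space of coefficients, with
all sides at least $\epsilon$, on which $H_c$ varies by $O(\epsilon)$ in a
fixed complex ball. Finitely many cells partition the space. For each window
we use cells of size $E^{-3}$. If a cell contains a point $c$ for which the
bounds of Lemmas~\ref{lem:vertex} and \ref{lem:chart}(b) hold there, we use
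the point $I_*$ and the variables \eqref{eq:K} of this $c$ for the whole
cell. The difference goes into $f$.

We need two levels of accuracy, $i=1,2$. Let $\rho_1=E^{-C}$ with $C$ large,
and put
\begin{equation}\label{eq:scales}
 L_i=\rho_i^{-10},\qquad\rho_2=L_1^{-50},\qquad
 \sigma_i=\exp(-\rho_i^{-3}),\qquad\zeta_i=\exp(-\rho_i^{-5}).
\end{equation}
Then choose $\beta$ a high power of $1/L_2$, $\beta_1$ a high power of
$\beta$, and $\delta$ a high power of $\beta_1$. This fixes $C_1$.

Call $w$ \emph{bad} if $|q\cdot\varpi|\le\beta$ for some $0<|q|\le L_2$, and
in addition either $|\hh''(q,q)|\le\beta$, or $|q'\cdot\varpi|\le\beta$ for
some $q'$ independent of $q$ with $|q'|\le L_2$. In the first case the twist
vanishes along the resonance. This can happen because $A$ may be indefinite.

\begin{lem}\label{lem:twist}
Except for a fraction $\beta^{1/3}$ of each cell, the bad points of a window
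have measure at most $\beta^{3/2}$. The same holds with $2\beta$ in the
definition of bad points.
\end{lem}

\proof
By the twist condition the double resonances have measure at most
$E^C\beta^2$. Let $q_J$ be the $J$-component of $q$. If $|q|/|q_J|$ exceeds a
suitable mild quantity, the term $g''$ dominates and $|\hh''(q,q)|>\beta$.
Otherwise fix $w$, and let $Q$ be $q_J\cdot(J-J(w))/|q_J|$ or its square. By
Lemma~\ref{lem:chart}(a) some variation of $c$, of norm at most
$E^{C\alpha}$, changes the 2-jet of $h$ at $I_*$ by $\eps Q$ and leaves the
leading $a_k(I_*)$ fixed. As in \eqref{eq:K} it changes $K$ by
$Q+O(E^{-1/3})$. Since $Q$ commutes with all functions that are independent
of the fast angles, $\hh$ changes by $Q+O(E^{-1/4})$. So the derivative in
$c$ of $(q\cdot\varpi,\hh''(q,q))$ at $w$ has a moderate right inverse. By
Lemma~\ref{lem:meas} both are $O(\beta)$ on a fraction $E^C\beta^2$ of the
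cell, with $C$ independent of $\beta$. Sum over $q$, integrate over $w$ and
use Markov's inequality. \qed

\vspace{1ex}

Subdivide into cells of size $\eps\delta$. In each one that contains a point
satisfying Lemma~\ref{lem:twist}, we use the coordinates \eqref{eq:win} and
the function $\hh$ of that point for the whole cell. Paired windows share
their cells. From now on $\hh$ does not depend on $c$.

A segment in the window that meets a bad point spends a fraction
$\beta E^{-C}$ of its length in the bad set with $2\beta$. So a random segment
meets a bad point with probability at most $E^C\beta^{1/2}$. Hence there is a
family of balls of radius $\beta_1$, with centres that are not bad, which
covers all but a fraction $1/E$ of the window, and in which any two balls are
joined by a sequence of balls with centres $\beta_1/2$ apart at most. We may
take their number moderate. Call $w$ \emph{free} if
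$|q\cdot\varpi|\ge\beta_1^2$ for $0<|q|\le L_2$. By the twist condition all
but a fraction $1/E$ of each ball is free.

We apply Lemma~\ref{lem:av} once more, to the remainder of \eqref{eq:win} and
the harmonics of order at most $L_i$ in $\vartheta$ and $(x,y)$. The domain is
$|\Im\vartheta|,|x|,|y|<\rho_i$, with $P$ and $xy$ restricted so that the
divisors keep their size. On a slightly smaller domain this gives a
\emph{fine chart} of level $i$, in which
\begin{equation}\label{eq:fine}
 K=\tilde h+O(\zeta_i),\qquad \tilde h=\hh+O(\delta).
\end{equation}
There are three kinds.
\begin{enumerate}
\item[0.] Near a free point we use level 2, and $\tilde h=\tilde h(P,xy)$.
\item[I.] If $|q\cdot\varpi|\ge\beta_1^{1/2}$ at the centre of a ball for all
  $0<|q|\le L_1$, we use level 1 on the whole ball. Again
  $\tilde h=\tilde h(P,xy)$.
\item[II.] Otherwise a primitive $q$ with $|q|\le L_1$ is nearly resonant.
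  Since the centre is not bad, we can use level 2 for $P$ within $\beta^2$ of
  it, keeping the multiples of $q$. Then
  $\tilde h=\tilde h(P,q\cdot\vartheta,xy)$.
\end{enumerate}
In each case $\tilde h$ is integrable on $x=y=0$. By a \emph{station} we mean
a Liouville torus of energy zero of this integrable system, whose
action-angle variables and inverse twist are bounded in $C^3$ by
$\sigma_i^{-C}$. In the cases 0 and I these are the tori $P=\text{const}$.
The local whiskers of a station are its products with the $x$-axis and the
$y$-axis. Stations of kind 0 serve to pass from one chart to another.

\begin{lem}\label{lem:unique}
Let a station of kind 0 lie over a free point of a ball of level $i$, in the
same or in an overlapping window. Then its local whiskers are
$\exp(-\rho_i^{-4})$-close in $C^1$ to those of a torus of energy zero in the
chart of the ball.
\end{lem}

\proof
Parametrize the unstable whisker by $(\vartheta,x)$ on a complex domain of
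width $\rho_2E^{-C}$. Up to $E^C\zeta_2$ the flow on it is
$\varpi\cdot\partial_\vartheta+\lambda x\partial_x$. The actions $P$ of the
other window are conserved by the flow up to $E^C\delta$. Expand them in
harmonics on the whisker. As the point is free, they are constant up to
$E^C\delta$. The coordinate $y$ of the other window satisfies
$\dot y=-\lambda y+O(E^C\delta)$, and it stays bounded in backward time. So it
is $O(E^C\delta)$. Exactness identifies the constant with the action of the
station. The same holds for the stable whisker.

Thus the whiskers lie in the fine chart of the ball. Repeat the argument
there, with $\zeta_i$ in place of $\delta$. In case II we use the conserved
components of $P$ and the energy. Cauchy's estimate gives closeness in $C^1$.
The values of $\log E$ in overlapping windows have ratio $1+o(1)$, and the
stated bound leaves room for this. \qed

\section{Splitting}\label{sec:split}

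We drop the index $i$. Let $\Sigma$ be the section of
Lemma~\ref{lem:model}(b), or $u=-\pi$ on a leg, intersected with $K=0$. It has
canonical coordinates $(a,p)$, with $a$ in a torus of dimension $n-1$. For the
heteroclinic orbits of Lemma~\ref{lem:model}(c) we take a transversal section.
In its slow plane we choose canonical coordinates in which the stable curve
is horizontal and the unstable curve has positive slope. Then $a$ lies in the
product of a short arc and the fast torus.

Let $\Tor$ be a torus of energy zero in a fine chart that is a graph over
$\vartheta$, of slope at most $\delta^{1/5}$. Cut its unstable whisker at
$|x|=\rho/4$, adjust $y$ so that $K=0$, and follow the flow to $\Sigma$. This
transition is exact symplectic. Its derivatives are moderate, by
\eqref{eq:win} near the torus and by Lemma~\ref{lem:model} further out. The
image is a Lagrangian graph $p=p^{\rm u}(a)$. Indeed, without the term
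$O(\delta)$ and for a flat torus it is invariant under translation of the fast
angles, so it is determined by the slow system, which is $E^{-1/4}$-close to
$K_0$. Likewise the stable whisker gives a graph $p^{\rm s}(a)$.

The two whiskers of one torus have the same periods, so that
\[
  (p^{\rm u}-p^{\rm s})\cdot\dee a=\dee G
\]
for a function $G$. Its gradient has a moderate Lipschitz constant. The same
holds on a heteroclinic section for two stations of kind 0 with the same $J$.
There $G$ exceeds its minimum by at least $E^{-o(1)}$ at the ends of the arc.

Suppose that $\{G\le\min G+\sigma\}$ misses a hypersurface
$a_l=\text{const}$ for each angle $a_l$. Then it lifts to a fundamental box in
the universal cover. Take the union $\Well$ of the cubes, in a grid of side
$\sigma^2$, that meet its component through a minimum point. We call $\Well$ a
\emph{well}. It satisfies
\begin{equation}\label{eq:well}
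 G\ge\min G+\sigma/2\ \text{ on }\partial\Well,\qquad
 |\nabla G|\le\sigma^{1/3}\ \text{ on }\Well .
\end{equation}
Any two of its points are joined in it by a path shorter than $\sigma^{-2n}$.
We say that a station is \emph{linked} to another if, on some well,
$p^{\rm u}$ of the first minus $p^{\rm s}$ of the second differs from
$\nabla G$ by at most $\sigma^{3n}$. Wells of level 2 will only link stations
of level 2.

To produce wells we need localized perturbations. Let $\tilde B$ be a smooth
function on phase space with small support. Convolve it with a Gaussian of
variance $\rho$ and truncate the Taylor series at degree $\rho^{-2}$. The
resulting polynomial $B$ has three properties. It approximates $\tilde B$ in
$C^m$ on the real domain, with error $O(\sqrt\rho\,|\tilde B|_{C^{m+1}})$. At
points with imaginary part at most $\sqrt\rho$ it is $O(\sup|\tilde B|)$, with
an additional factor $\exp(-\rho^{-1/2})$ at distance $E^{-C}$ from the
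support. Finally, its coefficients $c_{ab}$ are at most
$\exp(C/\rho)\sup|\tilde B|$. So for moderate $\tilde B$ we can add $tB$ to
$H$, with $|t|\le\tau=\exp(-\rho^{-2})$, and move only by a minute fraction of
a cell.

\begin{lem}\label{lem:net}
Let $F(c,s)\in\R^m$ be $\Lambda$-Lipschitz in a parameter $s$, which ranges
over a set of diameter at most $\Lambda$ in $\R^{m-1}$. Let $c$ range over a
subset of a cell. Suppose that for each $s$ there are $m$ such polynomials
$B_l$ for which $t\mapsto F(c+\sum t_lB_l,s)$, $|t|\le\tau$, is injective with
a $\Lambda$-Lipschitz inverse. Then those $c$ for which $|F(c,s)|\le\epsilon$
for some $s$ fill at most a fraction $\epsilon\Lambda^C\tau^{-m}$ of the cell.
\end{lem}

\proof
Fix $s$. Foliate a slightly enlarged cell by planes parallel to the $B_l$, and
cut them into cubes of diameter $\tau$ in $t$. In each cube the points with
$|F|\le2\epsilon$ have diameter at most $4\Lambda\epsilon$. So they fill a
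fraction $O((\Lambda\epsilon/\tau)^m)$ of the cell. Sum over a net of mesh
$\epsilon/\Lambda$ in $s$. \qed

\begin{lem}\label{lem:well}
Consider a family of tori as above, with at most $n-2$ parameters and a
moderate Lipschitz constant in them. Suppose that at fixed parameters the
torus depends on $\tilde h$ with Lipschitz constant at most
$\exp(\rho^{-1/4})$. Then, except for a fraction $\sigma^{1/2}$ of the cell,
every torus of the family has a well. The same holds for a given heteroclinic
pair.
\end{lem}

\proof
Let $\chi(a)$ be a smooth function with mild derivatives. In a flow box just
before $\Sigma$, let $\tilde B$ be the product of $-\chi(a)$ and a bump
function of time with integral one. Here $a$ is extended as a constant along
the flow of the chosen point of the cell, and we cut off away from the
whisker. The box can be taken of mild inverse size and at such a distance from
all other parts of the two whiskers. For the sections of
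Lemma~\ref{lem:model}(b) this is because the pendulum angle is monotone. In
the heteroclinic case we deal with a neighborhood of a single embedded orbit.

To first order, adding $t\tilde B$ to $K$ composes the transition to $\Sigma$
with $p\mapsto p+t\nabla\chi(a)$. The derivatives of $\tilde B$ are moderate,
independently of $\rho$. So the polynomial $B$ has the same effect up to
$O(t/E)$. On the complex domain of the fine chart, and on the other parts of
the whiskers, $B$ is $O(\exp(-\rho^{-1/2}))$. By Lemma~\ref{lem:av}, Cauchy's
estimate and the hypothesis, its effect there is far smaller. Thus, for
$|t|\le\tau$ and in the Lipschitz sense,
\begin{equation}\label{eq:dG}
  \partial_t\nabla G=\nabla\chi+O(1/E).
\end{equation}
For each angle $a_l$ take $n$ equally spaced hypersurfaces
$a_l=\text{const}$. Let $G_1,\dots,G_n$ be the minima of $G$ on them, and
$F=(G_m-G_n)_{m<n}$. Choose $\chi_m(a_l)$ equal to $1$ on the $m$-th
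hypersurface and to $0$ on the others. By \eqref{eq:dG}, $F-t$ has Lipschitz
constant $o(1)$ in $t$. Lemma~\ref{lem:net} gives $|F|>n\sigma$ for all
parameters, outside the stated fraction. Then some $G_m$ exceeds
$\min G+\sigma$. \qed

\vspace{1ex}

In a ball of kind I the lemma applies to the family of all stations. Two of
them at distance $\sigma^{4n}$ are then linked. By Lemma~\ref{lem:unique}, any
two stations of kind 0 over the ball are joined by a finite sequence of links.

\section{Resonant Gaps}\label{sec:gap}

In a ball of kind II the resonance opens a gap that may be much wider than
$\sigma$. The second level in \eqref{eq:scales} was introduced for this
reason. It resolves the resonances of order at most $L_1$, and it creates no
new gap inside the ball.

\begin{lem}\label{lem:gap}
Except for a fraction $\ee^{-L_1}$ of the cell, any two stations of kind 0
over a ball of kind II are joined by a finite sequence of links.
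\end{lem}

\proof
Put $\psi=q\cdot\vartheta$ and $P=P'+Yq$ with $P'\perp q$. Assume
$\hh''(q,q)>\beta$; the other sign is symmetric. Let
$s=-\min_Y\hh(P'+Yq,0)$. Its gradient is $-\varpi$, so we can complete $s$ by
linear coordinates $w'\in\R^{n-3}$. On $\ker\dee s$ the Hessian of $-s$ is a
Schur complement of $\hh''|_{TZ}$, so its inverse is bounded by $\beta^{-C}$.
By the Morse lemma in $Y$, the equation $\tilde h=0$ on $x=y=0$ is equivalent
to
\begin{equation}\label{eq:Y}
 Y=\Psi\big(\psi,P',\pm\sqrt X\big),\qquad X=s-V(\psi,w').
\end{equation}
Here $V=O(\beta^{-C}\delta)$, and $\Psi$ is equally close to a function
independent of $\psi$. The derivatives of $\Psi$ and $1/\partial_3\Psi$ are
bounded by $\beta^{-C}$. We only need $X\le\beta_1^{1/2}$. Put
$\bar V=\max_\psi V$ and $e=s-\bar V(w')$. For $e\ge0$ equation \eqref{eq:Y}
defines two tori $\Tor^\pm(e,w')$. Their slope is at most $\delta^{1/5}$,
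because $|\partial_\psi\sqrt X|^2\le\sup|\partial_\psi^2V|$. The free points
have $e\gg\delta^{1/2}$.

\emph{The potential.} Fix $w'$. Approximate $\cos m\psi$ and $\sin m\psi$,
$m=1,2$, cut off away from the chart, by polynomials as in
Section~\ref{sec:split}, but with variance $L_1^{-4}$. By Lemma~\ref{lem:av},
the derivatives of $V$ in these directions are $C^3$-close to the same
trigonometric functions. Apply Lemma~\ref{lem:net} to $(V'(\psi),V''(\psi))$.
Apply it also to the three divided differences $V[\psi_1,\psi_1]$,
$V[\psi_1,\psi_1,\psi_2]$, $V[\psi_1,\psi_1,\psi_2,\psi_2]$, with
$|\psi_1-\psi_2|\le\pi$. Except for a fraction $\exp(-L_1^8)$ of the cell,
neither vector is ever smaller than $\exp(-L_1^9)$. So critical points are
non-degenerate and critical values are distinct, quantitatively. In
particular $V$ has a unique maximum $\psi_*$, and
\begin{equation}\label{eq:morse}
 \bar V-V(\psi)\ge\mm\,\mathrm{dist}(\psi,\psi_*)^2,\qquad
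 \mm=\exp(-L_1^{10}).
\end{equation}

\emph{The wells.} A variation $\dot V$ changes $\bar V-V$ by
$O(|\dot V|_{C^1}\mathrm{dist}(\psi,\psi_*))$. By \eqref{eq:morse}, at fixed
$e\ge0$ the tori therefore depend on $\tilde h$ with Lipschitz constant
$\mm^{-C}$, and so does $\psi_*$. As $\mm^{-C}\le\exp(\rho_2^{-1/4})$,
Lemma~\ref{lem:well} applies at this $w'$, with the parameter $\sqrt e$. It
also applies to the family of all $(e,w')$ with $e\ge\delta^{1/2}$.

For $e=0$ consider the image in $\Sigma$ of the part $\psi=\psi_*$ of either
whisker. It has dimension $n-2$. Apply Lemma~\ref{lem:net} to $\nabla G$ on
this image. We use \eqref{eq:dG} with locally linear functions $\chi$, and
put the flow box on the other whisker, so that the image does not move
appreciably. Outside a fraction $\sigma^{1/5}$ of the cell,
$|\nabla G|\ge\sigma^{1/4}$ on the image. By \eqref{eq:well} the wells of
$\Tor^\pm(0,w')$ then stay at distance $\sigma^{1/3}$ from both images.

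By Fubini's theorem, outside a fraction $\ee^{-L_1}$ of the cell all this
holds for a proportion $1-o(1)$ of the $w'$.

\emph{The choice of $w'$.} Slide the paraboloids
$\delta^{1/4}|w'-w''|^2+\text{const}$ down until they touch the graph of
$\bar V$. At every point this graph is touched from below by one of the
functions $V(\psi,\cdot)$, whose second derivatives are much smaller. So the
vertex $w''$ is a uniformly Lipschitz function of the contact point, and the
contact points fill a fixed proportion of the ball. Choose a contact point
$w'_0$ with the properties above, and let $\ell$ be the slope there. The
paraboloid minus $V(\psi,\cdot)$ is non-negative and has second derivatives
$O(\delta^{1/4})$. Hence at $w'_0$
\begin{equation}\label{eq:gl}
 |\partial_{w'}V-\ell|^2\le C\delta^{1/4}X\quad(e\ge0),\qquad
 \bar V''=O(\delta^{1/4}).
\end{equation}
For $e\ge\delta^{1/2}$ the first bound holds at every $w'$, with $\ell=0$.

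\emph{The twist.} In action variables the energy level of the tori
$\Tor^\pm$ is the graph of $P'\mapsto\langle Y\rangle$, the mean over $\psi$.
The twist is the Hessian of this function. The main part of the Hessian of
$Y$ is
\[
 \pm\tfrac12\partial_3\Psi\,\big(X^{-1/2}\dee^2X
      -\tfrac12X^{-3/2}\dee X\otimes\dee X\big).
\]
On unit vectors $\xi,\xi'$ the rest is at most
$\beta^{-C}(1+|\dee X(\xi)|/\sqrt X)(1+|\dee X(\xi')|/\sqrt X)$. Put
$T_m=\langle X^{-m/2}\rangle$, and split the space into the kernel of
$\dee s-\ell\cdot\dee w'$ and a transversal line. We use \eqref{eq:gl} and
ignore factors $\beta^{\pm C}$. The block on the kernel is $T_1$ times a small
perturbation of $\dee^2s$. The transversal entry is of order $T_3$. The mixed
entries are $O(\delta^{1/8}T_2+T_1)=O(\beta_1^{1/4}\sqrt{T_1T_3})$. So the
Hessian has a moderate inverse, and the tori with $e\ge\sigma^{10n}$ in our
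families are stations.

For $e<0$ with $|e|$ of order $\sigma^{10n}$, the two branches \eqref{eq:Y}
join to a single torus of libration. By \eqref{eq:morse} its action has the
usual form near a saddle, $g_1e\log|e|+g_2$. The functions $g_1$, $1/g_1$ and
$g_2$ of $P'$ are analytic with bounds $\mm^{-C}$. Therefore $e$ times the
Hessian determinant is, up to $O(|e|^{1/2})$, a polynomial in $\log|e|$ of
degree $n-3$. Its leading coefficient is a multiple of
$g_1^{n-2}\det(\dee^2e|_{\ker\dee e})$, and by \eqref{eq:gl} it is at least
$\mm^C$ in modulus. So the polynomial is at least $\mm^C$ in modulus somewhere
in every interval of length one. We thus find such an $e$ for which the torus
of libration at $w'_0$ is a station.

\emph{The links.} Start from a free point, say on the side $+$, and use
Lemma~\ref{lem:unique}. In steps of $\sigma^{4n}$ move $w'$ to $w'_0$, and
then decrease $\sqrt e$ to $\sigma^{5n}$. The well of $\Tor^+(0,w'_0)$ avoids
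$\psi_*$. Over it the whiskers of $\Tor^+(\sigma^{10n},w'_0)$ and of the upper
branch of the torus of libration are both $\sigma^{4n}$-close to those of
$\Tor^+(0,w'_0)$. So these two stations are linked in both directions. The
lower branch is linked to $\Tor^-(\sigma^{10n},w'_0)$ in the same way. From
there we reach every free point on either side. \qed

\section{Transition Chain}\label{sec:chain}

We first show that an orbit can pass near a station with prescribed base
points on the incoming and outgoing sections.

\begin{lem}\label{lem:pass}
Let a station of level $i$ have an incoming link with well $\Well^-$ and an
outgoing link with well $\Well^+$. Put $T=\exp(\rho_i^{-4})$. There is a
$C^1$ family of orbit segments of energy zero, indexed by
$(a^-,a^+)\in\Well^-\times\Well^+$, that run from $(a^-,p^-)$ to $(a^+,p^+)$
near the two whiskers, with
\[
 p^-=p^{\rm s}(a^-)+O(T^{-1/2}),\qquad p^+=p^{\rm u}(a^+)+O(T^{-1/2}).
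\]
\end{lem}

\proof
Let $(\vartheta,P)$ now be action-angle variables near the station $P=P_0$,
with frequencies $\varpi(P)$. Transport the fibres $a=a^\mp$ by the flow to
the sections $|y|=\rho/4$ and $|x|=\rho/4$. The fibres are transversal to the
whiskers. So they become graphs $\vartheta=\vartheta^\mp(a^\mp,P)$, with
derivatives bounded by $\sigma^{-C}=T^{o(1)}$.

In the fine chart we solve the boundary value problem of Shilnikov
\cite{Shilnikov}. We prescribe $\vartheta,P,y$ at time $0$, and $x$ at a time
$T'$ close to $T$. For $\tilde h$ the product $xy$ is constant and
exponentially small, and $(\vartheta,P)$ moves almost linearly. The linearized
problem is solved successively for $xy$, for $(\vartheta,P)$, and for $x$
backward and $y$ forward in time. Its inverse is bounded by $T^C$. Since
$\zeta T^C\ll1$, the implicit function theorem gives a solution for $K$ whose
end points are $\zeta^{1/2}$-close in $C^1$.

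Choose a period $Q$ of the angles within distance $T^{o(1)}$ of
$T\varpi(P_0)$. Up to errors $\zeta^{1/3}$ in $C^1$, it remains to find $P$ on
the level of energy zero and $T'$ such that
\[
 T'\varpi(P)=Q+\vartheta^+(a^+,P)-\vartheta^-(a^-,P).
\]
By the twist condition this is a contraction problem in $T'$ and $T(P-P_0)$.
Its solution has $P-P_0=O(T^{-1+o(1)})$. \qed

\vspace{2ex}

\noindent\emph{Proof of Theorem~\ref{teo:main}.}
In each window the exceptional fractions of Lemmas~\ref{lem:twist},
\ref{lem:well} and \ref{lem:gap} add up to at most $\beta^{1/4}$. There are at
most $E^4$ windows in each chart \eqref{eq:nf}, and at most $L^C$ charts for
each $j$. So the total is summable. Almost surely, all the conclusions hold in
all windows with $j\ge j_0(c)$.

Two adjacent balls of a window share a free point. Hence any two stations of
kind 0 over the chosen family of balls are joined by links. These stations
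fill all but a fraction $2/E$ of the window. Overlapping windows therefore
have one in common, in the sense of Lemma~\ref{lem:unique}. For the same
reason two paired windows contain such stations with the same $J$. We select
one such pair using $\hh$ only, and Lemma~\ref{lem:well} links it in both
directions.

Thus for every $j_1\ge j_0$ there is a doubly infinite sequence of linked
stations that follows the path from the origin out to the leg $j_1$ and back.
Let $\Well_m$, $m\in\Z$, be its wells, with functions $G_m$. Given points
$a_m\in\Well_m$, join them by the segments of Lemma~\ref{lem:pass}. On the
$m$-th section the Liouville form is $\epsilon_mp\cdot\dee a+\dee\Theta_m$,
with $\epsilon_m>0$. Define the action of a segment as the integral of the
Liouville form, minus the value of $\Theta$ at its end, plus the value of
$\Theta$ at its start. The sum $\mathcal A$ of the actions of finitely many
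consecutive segments satisfies, at each interior section,
\[
 \epsilon_m^{-1}\frac{\partial\mathcal A}{\partial a_m}
   =p^+_m-p^-_m=\nabla G_m(a_m)+O(\sigma^{3n}).
\]
Here $p^+_m$ and $p^-_m$ are the momenta of the arriving and the departing
segment, and $\sigma$ belongs to the well $\Well_m$.

Fix the two extreme points and minimize $\mathcal A$ over the others. Suppose
that some $a_m$ lies on $\partial\Well_m$. Move it to the minimum of $G_m$
along a path shorter than $\sigma^{-2n}$. By \eqref{eq:well} this lowers
$\mathcal A$, which is impossible. So the minimum is interior, $p^+_m=p^-_m$,
and the segments form one orbit.

Let the number of segments tend to infinity in both directions, and extract a
subsequence along which every $a_m$ converges. In the limit all segments
match. The parts of this orbit that belong to the $j$-th leg and its vertices
lie at distance of order $2^{-j/2}$ from the origin. So the orbit is not
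constant, it stays within $O(2^{-j_1/2})$ of the origin, and it tends to the
origin at both ends. An equilibrium cannot be reached in finite time, so these
are the limits $t\to\pm\infty$. \qed

\vspace{2ex}

\noindent\emph{Remark.}
The hypothesis $n\ge4$ is needed because the path uses three actions for the
space $\Pi$ and a fourth to select the resonances. For $n=3$ no action is left
for this purpose, and our method gives no way around the strong resonances.

\end{document}
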